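\documentclass[10pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Vv}{\mathcal V}
\newcommand{\bb}{\mathfrak b}
\newcommand{\pp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\mathrm{Id}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\title{Euler flows whose fluid particles follow an incompressible Lagrangian stochastic model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
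\maketitle

\begin{abstract}
Pope's Lagrangian stochastic models replace a fluid particle in a turbulent flow by a Langevin process, with a pressure that keeps its position uniformly distributed. We show that this description is realized by weak solutions of the Euler equations on the torus, in every dimension $d\geq2$. For the homogeneous model we construct a random solution of the unforced equations, with an invertible measure preserving flow, in which the trajectory of a particle has exactly the law of the Langevin process. For every solution of the inhomogeneous model, the two trajectories can be made identical on the whole time interval with probability arbitrarily close to one. More generally, uniform position marginals and the mean momentum equation characterize the limits of particle statistics of weak Euler flows. The proof is a convex integration in the space of laws on paths, organized as a martingale.
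\end{abstract}
\centerline{{\bf Keywords} Lagrangian stochastic model; Euler equations; Generalized flow; Convex integration.}
\smallskip
\centerline{{\bf AMS 2020 Subject Classification} 35Q31, 35Q84, 60H10, 76F55.}
\tableofcontents

\section{Introduction}

Let $\TT^d$ be the flat torus, and fix $T>0$, $\beta\in\RR$, $\sigma\neq0$ and $\alpha\in\{0,1\}$. We study the incompressible Langevin model
\begin{equation}\label{model}
\begin{aligned}
&dX_t=U_t\,dt,\qquad dU_t=-\nabla P(t,X_t)\,dt-\beta\big(U_t-\alpha\EE(U_t|X_t)\big)dt+\sigma\,dW_t,\\
&\PP(X_t\in dx)=dx\quad\text{for all }t\in[0,T],
\end{aligned}
\end{equation}
in which the pressure $P$ is one of the unknowns. It is a simple instance of the models of Pope \cite{Pope}, which go back to Obukhov's proposal \cite{Obukhov} that the velocity of a fluid particle at large Reynolds number is a diffusion. The process $X$ is meant to stand for an integral curve of a random solution of the Euler equations
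\begin{equation}\label{euler}
\partial_tu+\dv(u\otimes u)+\nabla p=-\kappa u,\qquad \dv u=0,\qquad\text{with }\kappa=\beta(1-\alpha).
\end{equation}
When $\alpha=1$ the friction conserves momentum and \eqref{euler} is the unforced system. When $\alpha=0$ it is an external drag, which must be kept in the fluid equation.

Mathematical work on these models has taken them as given and asked whether they can be solved. Bossy, Jabir and Talay \cite{BJT} treated conditional nonlinearities without the constraint. Bossy, Fontbona, Jabin and Jabir \cite{BFJJ} constructed the first nontrivial solutions of \eqref{model}, for short times, in dimension one and with analytic data. Adding independent Ornstein--Uhlenbeck coordinates turns these into solutions in any dimension. The link with \eqref{euler} has remained a modelling assumption. It is tested through necessary conditions, such as uniform density and the averaged momentum equation \cite{Thomson,MCP}. Lagrangian statistics have also been studied in synthetic velocity fields, which do not solve the fluid equations \cite{OP,RC,JM}. To our knowledge, no solution of \eqref{euler} was known whose particles have Brownian velocities.

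The closest results on \eqref{euler} come from the theory of weak solutions. Sz\'ekelyhidi and Wiedemann \cite{SW}, building on \cite{DLS}, proved that every measure-valued solution in the sense of \cite{DM} is generated by a sequence of weak solutions. This concerns the distribution of $u$ at one point of space-time, holds in a limit, and says nothing on trajectories. Shnirelman \cite{Shnirelman} obtained a dissipative weak solution from a generalized flow in the sense of Brenier \cite{Brenier}, but did not prescribe the law of its trajectories.

The aim of this paper is to realize the law of \eqref{model} on whole trajectories. We call \emph{Lagrangian solution} a pair $(u,\Phi)$, where $u\in L^\infty(0,T;L^2(\TT^d))$ is a weak solution of \eqref{euler} and $\Phi:[0,T]\times\TT^d\to\TT^d$ is measurable, such that:
\begin{itemize}
\item $t\mapsto\Phi_t(a)$ is of class $C^1$, $\int\sup_t|\partial_t\Phi_t(a)|^2da<\infty$, and $\partial_t\Phi_t(a)=u(t,\Phi_t(a))$ for a.e. $(t,a)$;
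\item $\Phi_t$ preserves Lebesgue measure for every $t$, and is one-to-one outside a null set for a.e. $t$.
\end{itemize}
A \emph{random} Lagrangian solution depends measurably on a random parameter, and the \emph{label} $a$ is then drawn uniformly and independently. The equation itself contains no noise.

\begin{thm}\label{thm:general}
Let $d\geq2$ and let $(X,U)$ solve \eqref{model}. Assume that $\nabla P\in L^2((0,T)\times\TT^d)$, that $(X_0,U_0)$ has a density, and that $\EE|U_0|^2+\EE\int_0^T|U_t|^2dt<\infty$. For every $\eps>0$, one can construct on one probability space a copy of $(X,U)$, a random Lagrangian solution $(u,\Phi)$ of \eqref{euler} and a label $a$ such that:
\begin{itemize}
\item[i)] $\PP\big(\Phi_t(a)=X_t\text{ for all }t\in[0,T]\big)\geq1-\eps$ and $\sup_t\EE|\partial_t\Phi_t(a)-U_t|^2\leq\eps$;
\item[ii)] almost surely, $t\mapsto\partial_t\Phi_t(a)$ has quadratic variation $\sigma^2t\,\Id$;
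\item[iii)] almost surely, $\big|\int|u(t,x)|^2dx-\EE|U_t|^2\big|\leq\eps$ for a.e. $t$.
\end{itemize}
\end{thm}

For homogeneous turbulence the realization is exact.

\begin{thm}\label{thm:homog}
Let $d\geq2$, and let $\beta(t)$ and $\sigma(t)>0$ be continuous on $[0,T]$. Let $X_0$ be uniform, $U_0$ be a nondegenerate centered Gaussian vector independent of $X_0$, and
\[
dX_t=U_t\,dt,\qquad dU_t=-\beta(t)U_t\,dt+\sigma(t)\,dW_t .
\]
There is a random Lagrangian solution of the unforced Euler equations $(\kappa=0)$ such that $(\Phi_t(a))_{t\in[0,T]}$ has exactly the law of $X$. For any given $\eps>0$, it can be chosen so that iii) above holds.
\end{thm}

\begin{corollary}\label{cor:C0}
Let $d=3$, $C_0>0$, and let $k>0$ be a $C^1$ function on $[0,T]$ with $k'<0$. There is a random Lagrangian solution of the unforced Euler equations such that $u(t,x)$ is centered Gaussian with covariance $\frac23k(t)\,\Id$ for a.e. $(t,x)$, and whose particle velocity $U_t=\partial_t\Phi_t(a)$ is a Gaussian Markov process with
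\[
\EE|U^i_{t+\tau}-U^i_t|^2=C_0|k'(t)|\,\tau+o(\tau),\qquad i=1,2,3 .
\]
\end{corollary}

Thus Obukhov's hypothesis is compatible with the Euler equations, for every dissipation rate and every value of the Kolmogorov constant $C_0$. We also prove the counterpart of \cite{SW} for trajectories (Corollary \ref{cor:closure}).

The results have limits. For inhomogeneous solutions of \eqref{model} we do not know whether $\eps=0$ is possible in Theorem \ref{thm:general}~i). We do not claim that our solutions are inviscid limits, or that the energy of each realization is monotone. We prove no H\"older regularity; by \cite[Theorem 1.1]{Isett}, a spatial exponent above $1/3$ is impossible. Finally, $d\geq2$ is necessary, since divergence free fields on $\TT^1$ are constant.

The natural way to turn a cloud of interpenetrating particles into a flow is to sort them by velocity into thin layers separated by vortex sheets, as in \cite{SW}. Independent noises destroy such layers at every scale. Our main idea is to give half of the particles a \emph{common} realization of the small-scale noise, and the other half the opposite realization. This creates no force and does not change the averaged law. Within one half the noise is then a rigid translation, and layers survive. The small deformations needed for sorting are hidden in the part of the noise not yet used. Iteration produces a martingale of laws, in the spirit of stochastic localization \cite{Eldan}, whose limit is carried by a single flow.

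\medskip
The paper is organized as follows. Subsection \ref{sec:balanced} isolates the two linear conditions shared by \eqref{model} and \eqref{euler}. In Section \ref{sec:exact} we realize exactly every smooth law satisfying them, once perturbed by a Gaussian noise. Section \ref{sec:general} shows that such laws are dense, and Section \ref{sec:SDE} returns to \eqref{model}. Two technical lemmas are proved in the Appendix.

\medskip
From now on $d\geq2$, and we use the following notation.
\begin{itemize}
\item $E=C^1([0,T];\RR^d)$, with norm $\|\cdot\|$, and $\Omega=C^1([0,T];\TT^d)$. The velocity $U=\dot X$ of a path is also seen as an element of $\LL=L^2(0,T;\RR^d)$.
\item Measures $\mu$ on $\Omega$ are finite and satisfy $\int\|U\|_\infty^2d\mu<\infty$. A \emph{law} is a probability measure. A measure is \emph{smooth} if it is carried by $C^\infty$ paths.
\item If $S$ is a random or deterministic element of $E$, then $\mu*S$ is the image of $\mu\otimes law(S)$ under addition. Random summands are always independent.
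\item The density $\rho_\mu$, momentum $j_\mu$ and stress $R_\mu$ at time $t$ are the images under $X_t$ of $\mu$, $U_t\mu$ and $(U_t\otimes U_t)\mu$. The \emph{force} is $F_\mu=\partial_tj_\mu+\dv R_\mu$. We write $F\equiv F'$ if $F-F'$ vanishes on divergence free test fields on $(0,T)\times\TT^d$. For a smooth path $h$,
\begin{equation}\label{translate}
\rho_{\mu*h}(t,x)=\rho_\mu(t,x-h_t),\qquad F_{\mu*h}(t,x)=(F_\mu+\rho_\mu\ddot h)(t,x-h_t).
\end{equation}
\item $e_\mu(t)=\int|U_t|^2d\mu$ and $\|\mu\|_*=\sup_\Theta|\int\Theta\,d\mu|+\sup_t|e_\mu(t)|$, where $\Theta$ ranges over the $1$-Lipschitz functions on $\Omega$ bounded by $1$. For a law $\mu$ and $\EE\|S\|^2\leq1$,
\begin{equation}\label{starcont}
\|\mu*S-\mu\|_*\leq C(1+\sup e_\mu)\,(\EE\|S\|^2)^{1/2}.
\end{equation}
\end{itemize}

\subsection{The Lagrangian stochastic model and the mean momentum equation}\label{sec:balanced}

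We say that a measure $\mu$ is \emph{balanced} if $\rho_\mu(t)=\mu(\Omega)\,dx$ for all $t$ and $F_\mu\equiv0$. The second condition means that
\begin{equation}\label{balance}
\int\!\!\int_0^T\frac{d}{dt}\big[\psi(t,X_t)\big]\cdot U_t\,dt\,d\mu=0
\end{equation}
for all divergence free $\psi\in C_c^\infty((0,T)\times\TT^d)$, hence for all such $\psi$ of class $C^1$. The \emph{particle law} of a Lagrangian solution is the image of Lebesgue measure under $a\mapsto(\Phi_t(a))_t$. It is balanced when $\kappa=0$.

The drag is removed by the time change $s(t)=\int_0^te^{-\kappa r}dr$. Indeed $(u,\Phi)$ is a Lagrangian solution of \eqref{euler} if and only if $\tilde u(s(t),x)=e^{\kappa t}u(t,x)$ and $\tilde\Phi_{s(t)}=\Phi_t$ form one with $\kappa=0$.

\begin{lemma}\label{lem:balanced}
\begin{itemize}
\item[a)] Under the assumptions of Theorem \ref{thm:general}, the law of $\tilde X_{s(t)}=X_t$ is balanced on $[0,s(T)]$.
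\item[b)] If $\mu_1,\mu_2$ are balanced with the same mass and $\EE\|S\|^2<\infty$, then $\mu_1*S+\mu_2*(-S)$ is balanced. In particular $\mu_1*S$ is balanced if $S$ is symmetric.
\end{itemize}
\end{lemma}

\begin{proof}
a) Since $X_t$ is uniform, the drift in \eqref{model} belongs to $L^2(dt\otimes\PP)$, so $\EE\|U\|_\infty^2<\infty$. Apply It\^o's formula to $\psi(t,X_t)\cdot U_t$. The pressure drops out, and
\[
\EE\int_0^T\Big(\frac d{dt}\big[\psi(t,X_t)\big]-\kappa\psi(t,X_t)\Big)\cdot U_t\,dt=0 .
\]
For $\psi(t,x)=e^{\kappa t}\tilde\psi(s(t),x)$, this is \eqref{balance} for $\tilde X$ and $\tilde\psi$.

b) Translations preserve uniform densities. Let $h\in E$ and use \eqref{balance} for $\mu_i$ with the field $\psi(t,x+h_t)$. The left-hand side of \eqref{balance} for $\mu_i*h$ reduces to
\[
\mu_i(\Omega)\int_0^T\dot h_t\cdot\frac d{dt}\Big(\int\psi(t,x)\,dx\Big)dt ,
\]
which is odd in $h$.
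\end{proof}

\section{Exact realization of smooth laws perturbed by a Gaussian noise}\label{sec:exact}

In Sections \ref{sec:exact} and \ref{sec:general} we take $\kappa=0$.

\subsection{Noises, phases and beams}

For a centered Gaussian variable $B$ in $E$ and $\ell\in E^*$, set $Q_B(\ell)=\EE\,\ell(B)^2$. Let $Q_0(\ell)=\sup\{\ell(h)^2:\|h\|_{H^2(0,T)}\leq1\}$. We call $B$ a \emph{noise} if $cQ_0\leq Q_B\leq CQ_0$ for some $c,C>0$, that is, if its Cameron--Martin space is $H^2$. An example is $\xi+\xi't+\sigma\int_0^tW_s\,ds$, with $\xi,\xi'$ standard Gaussian vectors. We use the following standard facts \cite[Chapter 3]{Bogachev}; the $\xi_m$ are independent standard Gaussians.
\begin{itemize}
\item[(G1)] If $Z$ is centered Gaussian and $Q_Z\leq Q_B$, then $B=Z+B'$ in law with $B'$ centered Gaussian. Hence $\EE\|Z\|^2\leq\EE\|B\|^2$. If $B$ is a noise and $Q_Z\leq Q_B/2$, then $B'$ is a noise.
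\item[(G2)] If $Z=\sum\xi_mf_m$ and $\|\sum a_mf_m\|^2_{H^2}\leq A\sum a_m^2$ for all finite sequences $(a_m)$, then $Q_Z\leq AQ_0$.
\item[(G3)] A noise $B$ has the law of $\sum\xi_me_m$, where $(e_m)$ is any orthonormal basis of its Cameron--Martin space. The series converges in $E$, almost surely and in mean square.
\end{itemize}
In (G3) we always take a basis of polynomials, obtained by orthonormalization. For $\theta\in(0,1)$ put
\begin{equation}\label{smallnoise}
B_{n,\theta}=\theta\sum_{m\leq n}\xi_me_m+\sum_{m>n}\xi_me_m .
\end{equation}
This is a noise, and $\EE\|B_{n,\theta}\|^2$ is small if $n$ is large and then $\theta$ small. Moreover $B=G+B_{n,\theta}$ in law, with $G$ a centered Gaussian polynomial.

A noise can absorb small smooth deformations. We write $\mu'\preceq_\delta\mu$ if $\mu'$ is the image under $(\gamma,h)\mapsto\gamma+h$ of a measure on $\Omega\times E$ such that:
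\begin{itemize}
\item its first marginal is at most $e^\delta\mu$;
\item $h$ stays in a bounded subset of $C^\infty$, and $\|h\|_{C^3}\leq\delta$.
\end{itemize}
This relation is stable under finite sums and under convolution of both sides by the same variable. By gluing, $\mu''\preceq_{\delta'}\mu'\preceq_\delta\mu$ implies $\mu''\preceq_{\delta+\delta'}\mu$.

\begin{lemma}\label{lem:absorb}
For each $c>0$ there is $\delta_0>0$ with the following property. If $B$ is a noise with $Q_B\geq cQ_0$ and $\mu'\preceq_{\delta_0}\mu$, then there are centered Gaussian variables $Z,Z'$ with $C^\infty$ paths such that
\[
Q_{Z'}\leq Q_Z\leq\tfrac12Q_B\qquad\text{and}\qquad\mu'*Z'\leq2\,\mu*Z .
\]
\end{lemma}

Next we need measures with prescribed moments. A \emph{phase} is a triple $(\rho,v,\Sigma)$ of $C^\infty$ scalar, vector and matrix fields on $[0,T]\times\TT^d$, with $\rho>0$ and $\partial_t\rho+\dv(\rho v)=0$. We associate with it the system
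\begin{equation}\label{phaseode}
\dot X=v(t,X)+\Sigma(t,X)z,\qquad \dot z=\tfrac12(d+2-|z|^2)\,\big(\rho^{-1}\dv(\rho\Sigma)\big)(t,X),
\end{equation}
where $(\dv(\rho\Sigma))_k=\sum_i\partial_i(\rho\Sigma_{ik})$. The position $X_0$ is distributed as $\rho(0,x)\,dx$, and $z_0$ is uniform in the ball of radius $\sqrt{d+2}$. We identify the phase with the resulting measure on paths $X$. This is a version of Thomson's well-mixed models \cite{Thomson} with bounded velocities.

\begin{lemma}\label{lem:phase}
A phase is carried by a bounded set of $C^\infty$ paths. Its density is $\rho$, its momentum is $\rho v$ and its stress is $\rho(v\otimes v+\Sigma\Sigma^T)$.
\end{lemma}

Lemmas \ref{lem:absorb} and \ref{lem:phase} are proved in the Appendix.

Finally, $Y$ will denote a constant path whose value is a centered Gaussian vector with covariance a small multiple of $\Id$. Its density $\chi$ on $\TT^d$ is smooth and positive. The \emph{beam} of mass $m$ along a smooth path $\gamma$ is the measure $m\,\delta_\gamma*Y$. It is the phase $(\rho,\dot\gamma,0)$ with $\rho=m\chi(x-\gamma_t)$, and its force is $\rho\ddot\gamma$.

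\subsection{Main results}

Let $\Cc$ be the class of laws $\nu*B$, where $\nu$ is a smooth balanced law and $B$ is a noise. They are balanced by Lemma \ref{lem:balanced}~b).

\begin{thm}\label{thm:exact}
For every $\eta\in\Cc$ and $\eps>0$ there is a random Lagrangian solution whose particle law $\eta^\omega$ satisfies $\EE\,\eta^\omega=\eta$ and $\|\eta^\omega-\eta\|_*\leq\eps$ almost surely.
\end{thm}

To measure how far a law is from being carried by a flow, define the $\LL$-valued field $\Mm_\mu$ by $\Mm_\mu(t,x)\,dx=\int U\,\mathbf 1_{X_t\in dx}\,d\mu$. It is linear in $\mu$. For a balanced law $\eta$ it is the conditional mean of the \emph{whole} velocity history given $X_t=x$, and we set
\[
\Vv(\eta)=\int\!\!\int_0^T\|U-\Mm_\eta(t,X_t)\|_\LL^2\,dt\,d\eta=T\int\|U\|_\LL^2\,d\eta-\|\Mm_\eta\|_2^2 .
\]
Here $\|\cdot\|_2$ is the norm of $L^2((0,T)\times\TT^d;\LL)$. For a convex combination $\eta=\sum p_k\eta_k$ of balanced laws,
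\begin{equation}\label{variance}
\sum p_k\Vv(\eta_k)=\Vv(\eta)-\sum p_k\|\Mm_{\eta_k}-\Mm_\eta\|_2^2 .
\end{equation}

\begin{prop}\label{prop:split}
For every $\eta\in\Cc$ and $\eps>0$, $\eta$ is a finite convex combination $\sum p_k\eta_k$ of laws $\eta_k\in\Cc$ such that $\|\eta_k-\eta\|_*\leq\eps$ and
\[
\sum p_k\Vv(\eta_k)\leq(1-10^{-4})\,\Vv(\eta).
\]
\end{prop}

The proposition is proved in Subsection \ref{sec:split}, using two lemmas on beams from Subsection \ref{sec:beams}. We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Apply Proposition \ref{prop:split} repeatedly, with accuracy $\eps2^{-n}$ at step $n\geq1$, each time choosing a component with probability $p_k$. Let $\omega=(k_1,k_2,\dots)$ be the sequence of choices and $\eta_n^\omega$ the law reached after $n$ steps. This is a martingale, and $\EE\,\Vv(\eta_n^\omega)\to0$. For each $\omega$ the sequence is Cauchy for $\|\cdot\|_*$, so it converges weakly to a probability measure $\eta^\omega$ with uniform position marginals.

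Draw $\omega$, and then a path $X$ according to $\eta^\omega$. Given $(k_1,\dots,k_n)$, the law of $X$ is $\eta_n^\omega$. In particular $X$ has law $\eta$, and $\int\|U\|^2_\infty d\eta^\omega<\infty$ almost surely. Apply martingale convergence to the functionals in \eqref{balance}, for a countable dense set of $\psi$, and to $|U_t|^2$ for rational $t$. It follows that, almost surely, $\eta^\omega$ is balanced and $\|\eta^\omega-\eta\|_*\leq\eps$. Moreover
\[
\EE\int_0^T\|U-\EE(U|\omega,X_t)\|_\LL^2\,dt\leq\EE\,\Vv(\eta_n^\omega)\longrightarrow0 .
\]
Thus $U$ is, $dt\otimes\PP$ almost everywhere, a measurable function of $(\omega,t,X_t)$. So is the whole path $X$, which is determined by $X_t$ and $U$. In particular $U_t=u(\omega,t,X_t)$ for a measurable field $u$.

Fix $t_0$ such that $X$ is almost surely a function of $(\omega,X_{t_0})$. Put $a=X_{t_0}$ and write $X_t=\Phi_t(\omega,a)$. The label $a$ is uniform given $\omega$, hence independent of $\omega$. The particle law of $\Phi(\omega,\cdot)$ is $\eta^\omega$, so each $\Phi_t$ preserves Lebesgue measure. For a.e. $t$ the label is a function of $(\omega,X_t)$, so $\Phi_t$ is one-to-one outside a null set. Finally, $\eta^\omega$ has density $1$, momentum $u$ and stress $u\otimes u$. The continuity equation and \eqref{balance} then say that $u$ is a weak solution of \eqref{euler}.
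\end{proof}

\subsection{Correction and separation of beams}\label{sec:beams}

The first lemma lets one beam cancel small errors in the density and the force exactly. Put
\[
[\varphi]_l=\max_{i\leq l}\,\sup_t\|\partial_t^i\varphi(t,\cdot)\|_{C^3(\TT^d)} .
\]

\begin{lemma}\label{lem:correct}
Given $\chi$ and $m,\delta>0$, there is $\delta'>0$ with the following property. Let $\bb$ be the beam of mass $m$ along $\gamma$, and let $r,F$ be smooth fields with $\int r(t,x)\,dx=0$. Set
\[
\tilde r(t,x)=r(t,x+\gamma_t),\qquad\tilde F(t,x)=F(t,x+\gamma_t)-\tilde r(t,x)\,\ddot\gamma_t .
\]
If $[\tilde r]_3+[\tilde F]_1\leq\delta'$, there is a phase $\pp\preceq_\delta\bb$ with $\rho_\pp=\rho_\bb+r$ and $F_\pp\equiv F_\bb+F$. It depends continuously on $\gamma\in C^\infty$.
\end{lemma}

\begin{proof}
By \eqref{translate} it is enough to treat $\gamma=0$, with data $\tilde r,\tilde F$. Let $\Pi_L$ be the Leray projection, acting as the identity on constants, and let $\lambda=\sqrt{\delta'}$. Define
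\[
\rho=m\chi+\tilde r,\qquad j=-\nabla\Delta^{-1}\partial_t\tilde r+\int_0^t\Pi_L\tilde F\,ds,\qquad v=\frac j\rho,\qquad
\Sigma=\rho^{-1/2}\Big(\lambda^2\Id-\frac{j\otimes j}{\rho}\Big)^{1/2}.
\]
In $C^2([0,T]\times\TT^d)$, both $\tilde r$ and $j$ are $O(\lambda^2)$. For small $\lambda$ we therefore get a phase, with $v$ and $\Sigma$ of order $\lambda$ in $C^2$. Its stress is $\lambda^2\Id$, so its force is $\partial_tj\equiv\tilde F$. Differentiating \eqref{phaseode} twice gives $\|X-X_0\|_{C^3}\leq C\lambda$ for all its paths. Since also $\rho(0)\leq(1+C\lambda^2)m\chi$, we have $\pp\preceq_\delta\bb$ for small $\lambda$.
\end{proof}

The second lemma sorts beams with a common acceleration into nearly disjoint regions, while hardly moving their particles.

\begin{lemma}\label{lem:separate}
Let $\bb_1,\dots,\bb_N$ be beams with paths $\gamma_i$ and densities $\rho_i$. Let $J\subset(0,T)$ be a finite union of disjoint open intervals on which $\ddot\gamma_1=\dots=\ddot\gamma_N$. For every $\delta>0$ there are random phases $\pp_1,\dots,\pp_N$, taking finitely many values, whose densities $\rho_i'$ satisfy:
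\begin{itemize}
\item[i)] $\rho_i'(0)=\rho_i(0)$, and $\|U-\dot\gamma_i\|_{C^2}\leq\delta$ for every path of $\pp_i$;
\item[ii)] $\sum\rho_i'=\sum\rho_i$ and $\sum F_{\pp_i}\equiv\sum F_{\bb_i}$;
\item[iii)] $\EE\rho_i'=\rho_i$ and $\EE\int_{J\times\TT^d}\sum_{i<k}\rho_i'\rho_k'\leq\delta$.
\end{itemize}
In particular $\pp_i\preceq_{(1+T)\delta}\bb_i$.
\end{lemma}

\begin{proof}
On each interval of $J$ we work in the frame of $\gamma_1$. By \eqref{translate} this does not affect ii). The beams then have constant velocities $v_i$. We modify them in finitely many steps, and write $\rho_i$ for the current densities. An open set $O\subset J\times\TT^d$ is \emph{straight} if on $O$ the $i$-th phase has $v=v_i$ and $\Sigma=0$, for every $i$.

\medskip\noindent\emph{One laminate.}
Take $i\neq k$ and a small ball with closure in a straight set. Let $\zeta$ and $\zeta'$ be smooth and compactly supported in the ball, with $0\leq\zeta\leq\frac12\min(\rho_i,\rho_k)$ and $\zeta'=1$ on the support of $\nabla_{t,x}\zeta$. As $d\geq2$, there is a unit vector $n$ with $n\cdot v_i=n\cdot v_k$. For small $\ell>0$ and a sign $\pm$, set
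\[
L_i=\partial_t+v_i\cdot\nabla,\qquad\theta=\frac{n\cdot(x-tv_i)}\ell,\qquad\Psi=\mp\ell^2\zeta\cos\theta,\qquad r=\partial_n^2\Psi=\pm\zeta\cos\theta+O(\ell).
\]
Note that $L_i\theta=L_k\theta=0$. Define
\[
\rho_i'=\rho_i+r,\quad\rho_k'=\rho_k-r,\qquad q_i=-\partial_nL_i\Psi,\quad q_k=\partial_nL_k\Psi,\qquad v_l'=v_l+\frac{q_l}{\rho_l'}\,n\quad(l=i,k).
\]
The new densities are positive, and $L_l\rho_l'+\partial_nq_l=0$, which is the continuity equation. In the ball the old forces vanish, and
\[
\partial_t(\rho_l'v_l')+\dv(\rho_l'v_l'\otimes v_l')=n\Big(L_lq_l+\partial_n\frac{q_l^2}{\rho_l'}\Big).
\]
The sum over $l=i,k$ equals $\dv(\Pi\,n\otimes n)$, where
\[
\Pi=(L_k^2-L_i^2)\Psi+\frac{q_i^2}{\rho_i'}+\frac{q_k^2}{\rho_k'} .
\]
The functions $q_l/\ell$ and $\Pi/\ell^2$ vanish outside the support of $\nabla_{t,x}\zeta$. They are smooth functions of $(t,x,\theta,\ell)$, up to $\ell=0$, and periodic in $\theta$. Choose $K$ independent of $\ell$ with $|\Pi|\leq K\ell^2/2$, and give the $i$-th phase the matrix
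\[
\Sigma_i'=\ell\zeta'(\rho_i')^{-1/2}\big(K\,\Id-\ell^{-2}\Pi\,n\otimes n\big)^{1/2}.
\]
This adds the stress $K\ell^2\zeta'^2\Id-\Pi\,n\otimes n$. The total force thus changes by the gradient of $K\ell^2\zeta'^2$, and ii) is preserved.

The fields $v$ and $\Sigma$ have been changed only on the support of $\zeta'$. There, for $l=i,k$, system \eqref{phaseode} takes the form
\[
\dot X=v_l+\ell w,\qquad\dot\theta=n\cdot w,\qquad\dot z=w',
\]
with $w,w'$ smooth in $(t,x,\theta,z,\ell)$ and periodic in $\theta$. Indeed, the factor $\ell^{-1}$ produced by the divergence in $\dot z$ is cancelled by the factor $\ell$ in $\Sigma_i'$. Hence $\dot X-v_l$ and its first two time derivatives are $O(\ell)$ along all paths, and are at most $\delta$ for small $\ell$.

Choose the sign at random with equal probabilities. Then $\EE\rho_l'=\rho_l$. Since $\sum\rho_l$ is unchanged, the function $\Lambda=\sum_{l<l'}\rho_l\rho_{l'}$ decreases on average by exactly $r^2$.

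\medskip\noindent\emph{Iteration.}
Start from $O_0=J\times\TT^d$ and fix a small $\vartheta>0$. Given the straight set $O_p$, choose the pair $(i,k)$ that maximizes $A_p=\int_{O_p}\min(\rho_i,\rho_k)^2$. Cover most of $O_p$ by finitely many disjoint small balls, and take $\zeta$ constant on each ball except in a thin shell. We can arrange that $\int\zeta^2\geq A_p/5$ and that the supports of the $\zeta'$ have total measure at most $2^{-p}\vartheta$. Insert a laminate in every ball, with a common random sign. For small $\ell$ we have $\int r^2\geq A_p/12$. Remove the supports of the $\zeta'$ from $O_p$ to obtain the straight set $O_{p+1}$.

The densities are bounded by their fixed sum, so the Cauchy--Schwarz inequality gives $A_p\geq c\,(\int_{O_p}\Lambda_p)^2$ with $c>0$ independent of $p$. Therefore
\[
\EE\int_{O_0}\Lambda_{p+1}\leq\EE\int_{O_0}\Lambda_p-\frac c{12}\Big(\EE\int_{O_p}\Lambda_p\Big)^2,
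\]
and $\EE\int_{O_p}\Lambda_p\to0$. As $|O_0\setminus O_p|\leq2\vartheta$, property iii) holds for small $\vartheta$ and large $p$. The supports of all the $\zeta'$ are disjoint, and no field is changed on one of them at a later step. Outside them the $i$-th phase has velocity $\dot\gamma_i$. This gives i).
\end{proof}

\subsection{Proof of Proposition \ref{prop:split}}\label{sec:split}

Write $\Vv=\Vv(\eta)$. We may assume $\Vv>0$. Fix a small $\eps_1\in(0,\frac12)$, depending only on $\eta$ and $\eps$.

\medskip\noindent\textbf{Step 0. Making the noise small.}
Let $\eta=\nu_0*B_0$. By (G1) and (G2), $B_0=Y+B_1$ in law, with $B_1$ a noise and $Y$ a constant Gaussian path of small variance. We fix $Y$, and with it $\chi$. For a measure $\mu$ put
\[
\Gamma(\mu)=\frac12\iint\Big(\int_0^T\!\!\int\chi(x-\gamma_t)\chi(x-\gamma'_t)\,dx\,dt\Big)\|\dot\gamma-\dot\gamma'\|_\LL^2\,\mu(d\gamma)\mu(d\gamma').
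\]
If $\mu$ is a balanced law, then $\Vv(\mu*Y)=\Gamma(\mu)$. In particular $\Vv=\Gamma(\nu_0*B_1)$.

Using \eqref{smallnoise}, write $B_1=G_0+B$ with $G_0$ a Gaussian polynomial and $B$ a noise, and set $\nu=\nu_0*G_0$. Then $\Gamma(\nu)\to\Vv$ as $\EE\|B\|^2\to0$. We can thus arrange that
\[
\eta=\nu*Y*B,\qquad\nu\text{ is a smooth balanced law},\qquad\EE\|B\|^2\leq\eps_1^2,\qquad\Gamma(\nu)\geq\Vv/2 .
\]
Let $Q_B\geq cQ_0$, and let $\delta_0$ be given by Lemma \ref{lem:absorb} for the constant $c/2$. Fix $\delta\leq\delta_0/3$, small also in terms of $\nu$ and $\eps_1$.

\medskip\noindent\textbf{Step 1. Extracting finitely many beams.}
The space $C^\infty([0,T];\TT^d)$ is Polish, so it has a compact subset $\Kk$ such that $\lambda=\frac12\nu|_\Kk$ satisfies $\Gamma(\lambda)>\Vv/10$. Let $m$ be the mass of $\lambda$. Move each path of $\Kk$ to a nearest point of a finite $\delta_1$-net of $\Kk$ for the $C^3$ distance. This turns $\lambda$ into $\lambda'=\sum_{i=1}^Nm_i\delta_{\gamma_i}$, with $m_i>0$. For small $\delta_1$ we have $\lambda'\preceq_\delta\lambda$ and $\Gamma(\lambda')\geq\Vv/10$.

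Let $r,F$ be the density and the force of $(\lambda-\lambda')*Y$. These fields are smooth and $\int r\,dx=0$. As $\delta_1\to0$, the norms in Lemma \ref{lem:correct} tend to zero, uniformly over $\gamma\in\Kk$. Now write
\[
\nu*Y=\lambda*Y+\lambda*Y+(\nu-2\lambda)*Y .
\]
Replace the first term by $\lambda'*Y=\sum\bb_i$, where $\bb_i$ is the beam of mass $m_i$ along $\gamma_i$. The second term is an average of beams of mass $m$ along paths of $\Kk$. Replace each of these by the phase given by Lemma \ref{lem:correct} for $r,F$. The total density is unchanged, and so is the total force up to a gradient. We obtain a smooth balanced law
\[
\nu_1=\sum_{i=1}^N\bb_i+\nu'\preceq_\delta\nu*Y,\qquad\nu'\geq0 .
\]
If $\rho_i$ is the density of $\bb_i$, the continuous function $I(t)=\sum_{i<k}\|\dot\gamma_i-\dot\gamma_k\|_\LL^2\int\rho_i\rho_k\,dx$ satisfies
\begin{equation}\label{Ilower}
\int_0^TI(t)\,dt=\Gamma(\lambda')\geq\Vv/10 .
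\end{equation}

\medskip\noindent\textbf{Step 2. Giving the beams a common acceleration.}
Divide $[0,T]$ into windows $[j\tau,(j+1)\tau]$, with $\tau$ small. The open middle half of a window is its \emph{core}. In this step, constants may depend on everything chosen so far, but not on $\tau$. Take $\psi\in C_c^\infty(0,1)$ equal to $1$ on $[\frac14,\frac34]$. Lifting the paths to $\RR^d$, set
\[
\varphi_{ji}(t)=\psi(t/\tau-j)\,\big(\gamma_i(t)-\gamma_i(j\tau)-(t-j\tau)\dot\gamma_i(j\tau)\big).
\]
Then $|\varphi_{ji}^{(l)}|\leq C\tau^{2-l}$ for $l\leq3$, and $\gamma_i-\varphi_{ji}$ is affine on the $j$-th core.

Independently for each window, take vectors $g_j^0,\dots,g_j^N$ in $\RR^N$, each of law $\mathcal N(0,4N^2\,\Id)$, such that with probability at least $\frac12$
\begin{equation}\label{success}
g_j^i=g_j^0-\mathbf e_i\qquad\text{for all }i=1,\dots,N .
\end{equation}
Here $(\mathbf e_i)$ is the canonical basis. To obtain them, couple each $g_j^i+\mathbf e_i$ maximally with $g_j^0$; each coupling fails with probability at most $1/(2N)$. Put
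\[
S^i=\sum_{j}\sum_{k=1}^N(g_j^i)_k\,\varphi_{jk},\qquad i=0,\dots,N .
\]
All the $\pm S^i$ have the law of a single centered Gaussian variable $G$ with smooth paths. By (G2), $Q_G\leq C\tau Q_0$. For small $\tau$ we can therefore write
\[
B=G+B_2\quad\text{in law},\qquad Q_{B_2}\geq\tfrac c2Q_0 .
\]
When \eqref{success} holds, all the paths $\gamma_i+S^i$ have acceleration $\ddot S^0$ on the $j$-th core.

We now condition on the event that all coordinates of all the $g_j^i$ are at most $\tau^{-1/4}$ in absolute value. Its probability tends to $1$ as $\tau\to0$. We then round these coordinates down to the lattice $M^{-1}\mathbb Z$, with $M$ an integer so large that each $S^i$ moves by at most $\delta$ in $C^3$. Rounding preserves \eqref{success}. We keep the same notation. The family $g=(g^i_j)$ now takes finitely many values, and
\begin{equation}\label{Sbound}
|(S^i)^{(l)}|\leq C\tau^{7/4-l}\qquad(l\leq3).
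\end{equation}
Define the random law
\[
\nu_2=\frac12\sum_\pm\Big(\sum_{i=1}^N\bb_i*(\pm S^i)+\nu'*(\pm S^0)\Big).
\]
By construction, $\EE\nu_2\preceq_\delta\nu_1*G$ for small $\tau$.

The law $\nu_2$ need not be balanced, but $\frac12\sum_\pm\nu_1*(\pm S^0)$ is, by Lemma \ref{lem:balanced}~b). Their difference is a sum, with signs, of $2N$ terms $\frac12\sum_\pm\bb_i*(\pm S)-\bb_i$, where $S=S^i$ or $S^0$. By \eqref{translate}, the density and the force of such a term are
\[
r=\tfrac12\big(\rho_i(t,x-S)+\rho_i(t,x+S)\big)-\rho_i(t,x),\qquad
r\,\ddot\gamma_i+\tfrac12\ddot S\,\big(\rho_i(t,x-S)-\rho_i(t,x+S)\big).
\]
By Taylor's formula, $r$ is a sum of terms $S_pS_q\,\phi(t,x,S)$ with $\phi$ smooth. The last expression is a sum of terms $\ddot S\,S_q\,\phi(t,x,S)$. By \eqref{Sbound} these are $O(\tau^{7/2})$ and $O(\tau^{3/2})$ respectively. Space derivatives cost nothing, and each of the time derivatives we need costs at most $C/\tau$, also in the frame of the path $\gamma_1-S^1$. In that frame the total errors therefore satisfy
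\[
[\tilde r]_3+[\tilde F]_1\leq C\tau^{1/2}.
\]
For small $\tau$, Lemma \ref{lem:correct} applies to the beam $\frac12\bb_1*(-S^1)$, whose mass does not depend on $\tau$. Replacing this beam by a phase that cancels the errors, we get a smooth balanced law $\nu_3\preceq_\delta\nu_2$.

The law $\nu_3$ still contains the beams $\bb_i^+=\frac12\bb_i*S^i$. Denote their densities by $\rho_i^+$ and their velocities by $\Xi_i=\dot\gamma_i+\dot S^i\in\LL$. They have a common acceleration on the union $J$ of the cores where \eqref{success} holds. As $\tau\to0$, $S^i\to0$ in $E$ uniformly in $g$, and each core belongs to $J$ with probability at least $\frac12-o(1)$. Hence
\[
\liminf_{\tau\to0}\ \EE\int_{J\times\TT^d}\sum_{i<k}\rho_i^+\rho_k^+\|\Xi_i-\Xi_k\|_\LL^2\geq\frac14\cdot\frac12\cdot\frac12\int_0^TI(t)\,dt .
\]
By \eqref{Ilower}, we can fix $\tau$ such that
\begin{equation}\label{Jlower}
\EE\int_{J\times\TT^d}\sum_{i<k}\rho_i^+\rho_k^+\|\Xi_i-\Xi_k\|_\LL^2\geq\Vv/200 .
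\end{equation}

\medskip\noindent\textbf{Step 3. Sorting.}
For each value of $g$, replace the beams $\bb_i^+$ in $\nu_3$ by the random phases of Lemma \ref{lem:separate}, with a small accuracy $\delta_2\leq\delta/(1+T)$. Let $o$ denote the outcome of $g$ and of these phases, and $p_o$ its probability. We get finitely many smooth balanced laws $\nu_o$. The beams $\bb_i^+$ are distinct from the beam corrected in Step 2, so $\nu_o\preceq_\delta\nu_2$. Consequently
\begin{equation}\label{nubar}
\bar\nu:=\sum_op_o\nu_o\preceq_{3\delta}\nu*Y*G .
\end{equation}
Each $\nu_o$ is a law obtained from a measure at most $e^{2\delta}\nu*Y$ by moving paths by at most $2\delta+C\tau^{3/4}$ in $E$. Since $\|U\|_\infty^2$ is $\nu$-integrable, we may assume that $\delta$ and $\tau$ were chosen so small that
\begin{equation}\label{nuclose}
\|\nu_o-\nu*Y\|_*\leq\eps_1\qquad\text{for all }o .
\end{equation}

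By Lemma \ref{lem:separate}~i), the field $\Mm_{\nu_o}$ equals $\sum\rho_i'\,\Xi_i+O(\delta_2)$ plus a term that depends only on $g$. We have the identity
\[
\Big\|\sum_i\rho_i'\Xi_i\Big\|_\LL^2=\Big(\sum_i\rho_i'\Big)\sum_i\rho_i'\|\Xi_i\|_\LL^2-\sum_{i<k}\rho_i'\rho_k'\|\Xi_i-\Xi_k\|_\LL^2 .
\]
Since $\sum\rho_i'=\sum\rho_i^+$ and $\EE(\rho_i'|g)=\rho_i^+$, the variance of $\sum\rho_i'\Xi_i$ given $g$ is, at each point $(t,x)$,
\[
\sum_{i<k}\big(\rho_i^+\rho_k^+-\EE(\rho_i'\rho_k'|g)\big)\|\Xi_i-\Xi_k\|_\LL^2 .
\]
Integrate this over $J\times\TT^d$, and use \eqref{Jlower} and Lemma \ref{lem:separate}~iii). For small $\delta_2$, the fields $w_o=\Mm_{\nu_o}-\Mm_{\bar\nu}$ satisfy
\begin{equation}\label{wlower}
\sum_op_o\|w_o\|_2^2\geq\Vv/300 .
\end{equation}

\medskip\noindent\textbf{Step 4. Opposite common noises.}
Apply Lemma \ref{lem:absorb} to \eqref{nubar} and the noise $B_2$. It gives $Z$ and $Z'$, and $B_2=Z+B_3$ in law with $B_3$ a noise. Using \eqref{smallnoise}, write $B_3=G'+B'$ with $G'$ a Gaussian polynomial and $B'$ a noise. We will take $\EE\|B'\|^2$ very small. Set
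\[
\mu=\nu*Y*G*Z*G',\qquad H=Z'+G' .
\]
Then $\mu$ is a smooth balanced law, $H$ is a symmetric variable with smooth paths, and
\begin{equation}\label{dominate}
\eta=\mu*B',\qquad\bar\nu*H\leq2\mu .
\end{equation}
Since $Q_H\leq Q_B$, (G1) gives $\EE\|H\|^2\leq\eps_1^2$, so that $\PP(\|H\|\leq2\eps_1)\geq\frac34$. For any $\eps_2>0$ we can thus find finitely many disjoint Borel sets $A$ in the ball of radius $2\eps_1$ of $E$, of diameter at most $\eps_2$, whose probabilities $p_A=\PP(H\in A)$ are positive and add up to at least $\frac12$. Let $H_A$ be $H$ conditioned on $A$, and define
\[
\nu_{o,A}=\tfrac12\big(\nu_o*H_A+\bar\nu*(-H_A)\big),\qquad\eta_{o,A}=\nu_{o,A}*B' .
\]
By Lemma \ref{lem:balanced}~b), $\nu_{o,A}$ is a smooth balanced law, so $\eta_{o,A}\in\Cc$. By the symmetry of $H$ and \eqref{dominate},
\[
\sum_{o,A}\tfrac12p_op_A\,\nu_{o,A}\leq\tfrac12\,\bar\nu*H\leq\mu .
\]
The difference between $\mu$ and the left-hand side is therefore a nonnegative measure. It is smooth and balanced, and has mass $p_\star\geq\frac12$. Convolving with $B'$, we obtain the exact decomposition
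\begin{equation}\label{decomp}
\eta=\sum_{o,A}\tfrac12p_op_A\,\eta_{o,A}+p_\star\eta_\star,\qquad\eta_\star\in\Cc .
\end{equation}

By \eqref{starcont}, \eqref{nuclose} and $e_\nu\leq e_\eta$, we have $\|\eta_{o,A}-\eta\|_*\leq C(1+\sup e_\eta)\,\eps_1$, which is at most $\eps$ for small $\eps_1$. Since $p_\star\geq\frac12$, \eqref{decomp} gives $\|\eta_\star-\eta\|_*\leq\eps$ as well.

It remains to estimate the gain. For a balanced law $\varrho$ and $h\in E$ we have $\Mm_{\varrho*h}(t,x)=\Mm_\varrho(t,x-h_t)+\dot h$. Hence
\[
\Mm_{\eta_{o,A}}-\sum_{o'}p_{o'}\Mm_{\eta_{o',A}}=\tfrac12\,\EE\,w_o\big(t,x-H_A(t)-B'(t)\big).
\]
The path $H_A+B'$ lies within $\eps_2+\|B'\|$ of a fixed element of $A$. Translation by a fixed path preserves $\|\cdot\|_2$, and translations are continuous in $L^2$. The $w_o$ are finitely many and were fixed before $B'$ and $\eps_2$. So, if $\eps_2$ and $\EE\|B'\|^2$ are small enough, \eqref{wlower} gives for every $A$
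\[
\sum_op_o\|\Mm_{\eta_{o,A}}-\Mm_\eta\|_2^2\geq\sum_op_o\Big\|\Mm_{\eta_{o,A}}-\sum_{o'}p_{o'}\Mm_{\eta_{o',A}}\Big\|_2^2\geq\frac15\sum_op_o\|w_o\|_2^2\geq\frac{\Vv}{1500}.
\]
As $\sum_A\frac12p_A\geq\frac14$, formula \eqref{variance} shows that in \eqref{decomp} the mean value of $\Vv(\cdot)$ is at most $(1-\frac1{6000})\Vv$. \qed

\section{The case of a general balanced law}\label{sec:general}

For a noise $B$, let $\mu_B$ be the law of $y+B$, where $y$ is a constant path uniformly distributed on $\TT^d$.

\begin{thm}\label{thm:density}
Let $\eta$ be a balanced law and $\eps>0$. There is $\eta'\in\Cc$ with $\|\eta'-\eta\|_*\leq\eps$. If $\eta\ll\mu_B$ for some noise $B$, we can require in addition that $\eta'\ll\mu_B$ and $\|\eta'-\eta\|_{TV}\leq\eps$.
\end{thm}

\begin{proof}
We approximate the paths by polynomials, and restore the balance with one phase of small mass and energy.

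\medskip\noindent\emph{Approximation.}
Let $X$ have law $\eta$. We choose random polynomial paths $X^n$, of bounded degree for each $n$, such that $X^n\to X$ in $C^1$ almost surely. In general, take the Bernstein polynomials of a lift of $X$, and let $B$ be any noise. If $\eta=f\mu_B$, use (G3) to realize $X=y+\sum\xi_me_m$ on $\TT^d\times\RR^{\mathbb N}$, under the measure with density $f(y+\sum\xi_me_m)$ with respect to $dy\otimes\mathcal N(0,1)^{\otimes\mathbb N}$. Then take $X^n=y+\sum_{m\leq n}\xi_me_m$.

Fix $Y$ of variance so small that $\eta*Y$ is close to $\eta$ for $\|\cdot\|_*$, and also in total variation in the second case. The latter follows from the continuity of translations in $y$ in $L^1$. Let $(1,j,R)$ be the density, momentum and stress of $\eta*Y$. As this law is balanced, $\dv j=0$ and
\[
j(t)=j(0)-\int_0^t\Pi_L\dv R\,ds .
\]

Let $\lambda_n$ be the law of $X^n$ restricted to the event $\{\|X^n-X\|\leq1,\ \|\dot X^n\|_\infty\leq n\}$, whose probability tends to $1$. It is carried by a bounded set of polynomials of bounded degree. So the density, momentum and stress $(\rho_n,j_n,R_n)$ of $\lambda_n*Y$ are smooth. By dominated convergence they tend to $(1,j,R)$ uniformly in $(t,x)$, together with all their space derivatives. The field
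\[
\bar j_n(t)=j(0)-\int_0^t\Pi_L\dv R_n\,ds
\]
is smooth and divergence free, and converges uniformly to $j$.

\medskip\noindent\emph{Restoring the balance.}
Fix a small $\vartheta>0$ and take $n$ so large that $|\rho_n-1|\leq\vartheta$ and $|\bar j_n-j_n|\leq\vartheta$. Put
\[
\rho=1+2\vartheta-\rho_n\in[\vartheta,3\vartheta],\qquad v=\frac{\bar j_n-j_n}\rho,\qquad
\Sigma=\rho^{-1/2}\big(2\vartheta\,\Id-\rho\,v\otimes v\big)^{1/2}.
\]
Since $\rho|v|^2\leq\vartheta$ and $\dv\bar j_n=0$, this defines a phase $\pp$. Its mass is at most $3\vartheta$ and its stress is $2\vartheta\,\Id$, so $e_\pp=2d\vartheta$. The measure $\lambda_n*Y+\pp$ has density $1+2\vartheta$ and force $\partial_t\bar j_n+\dv R_n\equiv0$. Thus, with the notation \eqref{smallnoise},
\[
\eta'=\frac{\lambda_n*Y+\pp}{1+2\vartheta}*B_{n,\theta}\in\Cc .
\]
By \eqref{starcont}, $\eta'$ is as close as we wish to $\eta*Y$ for $\|\cdot\|_*$, if we take $\vartheta$ small, then $n$ large, then $\theta$ small.

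\medskip\noindent\emph{Total variation.}
Suppose $\eta=f\mu_B$, and work in the coordinates $(y,\xi)$. As $\theta\to0$, the law of $X^n+B_{n,\theta}$ converges in total variation to the measure whose density is the conditional expectation of $f$ given $(y,\xi_1,\dots,\xi_n)$. By martingale convergence, this measure tends to $\eta$ in total variation as $n\to\infty$. Convolution with $Y$ does not increase the distance. The restriction defining $\lambda_n$, the phase $\pp$ and the normalization contribute $o(1)+O(\vartheta)$. Hence $\eta'$ is also close to $\eta*Y$ in total variation. Finally, the laws of $B_{n,\theta}$ and $B$ are equivalent and smooth paths are Cameron--Martin directions, so $\eta'\ll\mu_B$.
\end{proof}

\begin{corollary}\label{cor:closure}
A law on $\Omega$ is balanced if and only if it is a limit, for $\|\cdot\|_*$, of particle laws of deterministic Lagrangian solutions of the unforced Euler equations.
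\end{corollary}

\begin{proof}
If $\eta$ is balanced, apply Theorems \ref{thm:density} and \ref{thm:exact} and take one realization. Conversely, convergence for $\|\cdot\|_*$ implies weak convergence of the laws and uniform convergence of the energies. So $\rho$, $j$ and $R$ converge weakly for each $t$, with uniform bounds, and a limit of balanced laws is balanced.
\end{proof}

\begin{remark}
Corollary \ref{cor:closure} applies to finite energy solutions of Pope's generalized Langevin model \cite{Pope}, in which the friction is a matrix and both coefficients depend on $(t,x)$. Indeed the friction term has zero conditional mean given $X_t$, so the proof of Lemma \ref{lem:balanced}~a) applies with $\kappa=0$ when the coefficients are bounded.
\end{remark}

\section{Euler flows for the incompressible Langevin SDE}\label{sec:SDE}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The drift in \eqref{model} is almost surely square integrable in time. Hence, given $(X_0,U_0)$, the law of $U$ is absolutely continuous with respect to that of $U_0+\sigma W$ \cite[Chapter 7]{LS}. Since $(X_0,U_0)$ has a density, the law $\eta$ of $X$ satisfies $\eta\ll\mu_B$ with $B=\xi+\xi't+\sigma\int_0^tW_s\,ds$.

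The time change of Subsection \ref{sec:balanced} preserves $H^2$, so it maps $B$ to a noise. It maps $\eta$ to a balanced law by Lemma \ref{lem:balanced}~a). Apply Theorems \ref{thm:density} and \ref{thm:exact} in the new time, and then return to the original one. For any $\eps'>0$, we get a random Lagrangian solution of \eqref{euler} such that the law $\eta'$ of $X'=(\Phi_t(a))_t$ satisfies
\[
\eta'\ll\mu_B,\qquad\|\eta'-\eta\|_{TV}\leq\eps',\qquad\sup_t|e_{\eta'}-e_\eta|\leq\eps',
\]
and such that iii) holds with $\eps'$. Absolute continuity gives ii).

Enlarge the probability space so that it carries a copy of $X$ maximally coupled with $X'$. Then $\PP(X\neq X')\leq\eps'$, and
\[
\EE|\dot X'_t-U_t|^2\leq2\,\EE\big[(|\dot X'_t|^2+|U_t|^2)\mathbf 1_{X\neq X'}\big]\leq2\eps'+4\,\EE\big[\|U\|_\infty^2\mathbf 1_{X\neq X'}\big].
\]
The right-hand side tends to zero with $\eps'$, which proves i).
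\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homog}]
Let $\xi$ be an independent standard Gaussian vector and $B_t=\xi+\int_0^tU_s\,ds$. The Cameron--Martin space of $B$ consists of the paths $h$ with arbitrary $h(0),\dot h(0)$ and with $(\ddot h+\beta\dot h)/\sigma\in L^2$. This is $H^2$, so $B$ is a noise. The law of a uniformly distributed constant path is smooth and balanced, and its convolution with $B$ is the law of $X$. That law is therefore in $\Cc$, and Theorem \ref{thm:exact} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C0}]
Apply Theorem \ref{thm:homog} with the coefficients of Pope's simplified Langevin model,
\[
\beta=\Big(\frac12+\frac34C_0\Big)\frac{|k'|}k,\qquad\sigma^2=C_0|k'|,
\]
and with $U_0$ of covariance $\frac23k(0)\,\Id$. Then $U_t$ has covariance $\frac23k(t)\,\Id$ and is independent of $X_t$, and its increments have the stated variance. For a.e. $t$, the pair $(X_t,U_t)$ has the law of $(x,u(t,x))$ with $x$ uniform and independent of $u$. This identifies the law of $u(t,x)$.
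\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem:absorb}}

Let $\delta=\delta_0<\frac12$, and let $\mathcal H$ be the set of shifts in the relation $\mu'\preceq_\delta\mu$. Extend each $h\in\mathcal H$ to the circle $\RR/2T\mathbb Z$ by a linear operator that is bounded in every $C^k$ norm \cite{Seeley}. Expand the extension as $\sum_{m\geq1}h_mf_m$, where $(f_m)$ is the real trigonometric orthonormal basis of $H^2$ on the circle, ordered by frequency. Then $\sum m^2h_m^2\leq C\delta^2$, and $r_m=\sup_{h\in\mathcal H}|h_m|$ decays faster than any power of $m$.

Set $z_m=c/2$ for $m\leq M$ and $z_m=r_m+2^{-m}$ for $m>M$. Take $M$ so large that $z_m\leq c/2$ for all $m$ and $\sum_{m>M}m^2r_m\leq\delta^2$. With $\epsilon_m=\delta/m^2$, define on $[0,T]$
\[
Z=\sum\sqrt{z_m}\,\xi_mf_m,\qquad Z'=\sum\sqrt{z_m(1-\epsilon_m)}\,\xi_mf_m .
\]
These variables have $C^\infty$ paths, and $Q_{Z'}\leq Q_Z\leq\frac c2Q_0\leq\frac12Q_B$ by (G2). Maximizing the ratio of the two densities gives
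\[
\mathcal N\big(h_m,z_m(1-\epsilon_m)\big)\leq(1-\epsilon_m)^{-1/2}\exp\Big(\frac{h_m^2}{2z_m\epsilon_m}\Big)\,\mathcal N(0,z_m).
\]
Taking the product over $m$, we get $law(h+Z')\leq K\,law(Z)$ for all $h\in\mathcal H$, where
\[
\log K\leq\sum_m\epsilon_m+\frac1{c\delta}\sup_{h\in\mathcal H}\sum_{m\leq M}m^2h_m^2+\frac1\delta\sum_{m>M}m^2r_m\leq\Big(3+\frac Cc\Big)\delta .
\]
Therefore $\mu'*Z'\leq Ke^\delta\mu*Z\leq2\,\mu*Z$ if $\delta$ is small in terms of $c$ and $T$. \qed

\subsection{Proof of Lemma \ref{lem:phase}}

The vector field in \eqref{phaseode} is smooth on the product of $\TT^d$ with the closed ball of radius $\sqrt{d+2}$, and its $z$-component vanishes on the boundary. So it has a global smooth flow, and all derivatives of its trajectories are uniformly bounded. With $w=\rho^{-1}\dv(\rho\Sigma)$,
\[
\partial_t\rho+\dv_x\big(\rho(v+\Sigma z)\big)+\dv_z\big(\tfrac12(d+2-|z|^2)\rho w\big)=z\cdot\dv(\rho\Sigma)-\rho\,z\cdot w=0 .
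\]
Hence, at every time, $(X_t,z_t)$ is distributed as the product of $\rho(t,x)\,dx$ with the uniform law on the ball. This law is centered and has covariance $\Id$, which gives the three moments. \qed

\end{document}
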